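\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}
\usepackage{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\Omegaish}{\widetilde{\Omega}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{oq}{Open Question}

\title{Tight Bounds for Exact Hopsets in Sparse Graphs,\\ and a New Lower Bound for Shortcut Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An \emph{exact hopset} (respectively, a \emph{shortcut set}) is a set of edges added to a graph so that all distances (respectively, all reachabilities) are witnessed by paths with few edges.
The natural budget for the added edges is the number $m$ of edges in the input.
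We prove the following lower bounds, all on $n$-node graphs with $m = O(n)$:
\begin{enumerate}
\item There are undirected weighted graphs in which every exact hopset on $O(m)$ edges has hopbound $\Omega(n^{1/2})$.
This is tight up to a logarithmic factor.

\item For every budget $n \le s \le n^2$, there are undirected weighted graphs in which every exact hopset on $s$ edges has hopbound at least $n^{1-o(1)}/\sqrt{s}$.
This is tight up to the $n^{o(1)}$ factor, so sparse graphs are essentially the hardest inputs at every budget.

\item There are directed graphs in which every shortcut set on $O(m)$ edges leaves diameter $\Omega(n^{1/4})$.
The previous bound was $\Omega(n^{2/9})$.
\end{enumerate}
\end{abstract}

\section{Introduction}

This paper is about \emph{hopsets} and \emph{shortcut sets}, the preprocessing step behind many parallel algorithms for shortest paths and reachability \cite{UY91, Fineman20, JLS19, RHMGZ23, CF23}.

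\begin{definition} [Exact Hopsets]
Let $G$ be a graph with positive edge weights.
Let $H$ be a set of new edges $(u,v)$, each with weight $\dist_G(u,v) < \infty$.
Then $H$ is an \emph{exact hopset with hopbound $\beta$} if every pair of nodes at finite distance has a shortest path in $G \cup H$ with at most $\beta$ edges.
\end{definition}

\begin{definition} [Shortcut Sets \cite{Thorup92}]
A \emph{shortcut set} of a directed graph $G$ is a set $H$ of edges from its transitive closure.
The \emph{diameter} of $G \cup H$ is its largest finite distance, counted in edges.
\end{definition}

An algorithm on an $m$-edge graph can scan $O(m)$ additional edges at no asymptotic cost, and $m$ is the budget in Thorup's original question about shortcuts \cite{Thorup92}.
Two elementary observations frame the problem for this budget:
\begin{enumerate}
\item Joining all pairs among about $\sqrt{s}$ random nodes gives an exact hopset on $s$ edges with hopbound $O(n \log n/\sqrt{s})$ \cite{UY91}.
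This is known as \emph{folklore sampling}.
For $s = n$ it gives hopbound $\Oish(n^{1/2})$.

\item A lower bound proof that examines $p$ hard node pairs cannot handle a budget of $p$, since each pair can then be joined directly.
To handle a budget of $cm$, it must pack more than $cm$ long and essentially different paths into only $m$ edges.
\end{enumerate}

The strongest known constructions have roughly as many edges as hard pairs, so the second observation stops them short of budget $O(m)$.
This left open whether an algorithm can beat folklore sampling by spending $O(m)$ or $m^{1+o(1)}$ edges on a sparse graph.
We show that it cannot, by a method that makes the hard instances sparse at almost no cost.

\subsection{Prior Work}

Table \ref{tab:history} collects the relevant bounds.
The main points are these:
\begin{itemize}
\item Bodwin and Hoppenworth \cite{BH23} proved that folklore sampling is optimal for exact hopsets up to logarithmic factors, when the input may have as many edges as the hopset.
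They also proved an $\Omegaish(n^{1/4})$ lower bound for shortcut sets on $O(n)$ edges, which Vassilevska Williams, Xu, and Xu \cite{VXX24} simplified and sharpened to $\Omega(n^{1/4})$.

\item Hesse \cite{Hesse03} refuted Thorup's conjecture that $m$ shortcuts always give polylogarithmic diameter, with a lower bound of $\Omega(n^{1/17})$.
The exponent for budget $O(m)$ was raised to $1/11$ by Huang and Pettie \cite{HP21}, to $1/8$ by Lu, Vassilevska Williams, Wein, and Xu \cite{LVWX22}, to $1/5$ in \cite{VXX24}, and to $2/9$ by Hoppenworth, Xu, and Xu \cite{HXX25}.
The last of these is the benchmark quoted in the recent papers \cite{Reviving25, BFHHS26}.

\item Lower bounds for shortcut sets carry over to exact hopsets in directed graphs, and \cite{HXX25} also gives an $\Omega(n^{2/7})$ bound for exact hopsets of linear size in unweighted graphs.
We know of no earlier lower bound for exact hopsets on $O(m)$ edges that approaches $n^{1/2}$.
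\end{itemize}

\begin{table}[t]
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
& \textbf{Budget} & \textbf{Upper Bound} & \textbf{Prior Lower Bound} & \textbf{This Paper} \\
\hline
\textbf{Exact} & $O(n)$ & $\Oish(n^{1/2})$ \cite{UY91} & $\Omegaish(n^{1/2})$ \cite{BH23} & \\
\cline{2-5}
\textbf{Hopsets} & $O(m)$ & $\Oish(n^{1/2})$ \cite{UY91} & $n^{\Omega(1)}$ \cite{Hesse03, HXX25} & $\Omega(n^{1/2})$ \\
\hline
\textbf{Shortcut} & $O(n)$ & $\Oish(n^{1/3})$ \cite{KP22} & $\Omega(n^{1/4})$ \cite{BH23, VXX24} & \\
\cline{2-5}
\textbf{Sets} & $O(m)$ & $\Oish(n^{1/3})$ \cite{KP22} & $\Omega(n^{2/9})$ \cite{HXX25} & $\Omega(n^{1/4})$ \\
\hline
\end{tabular}
\end{center}
\caption{\label{tab:history} Worst-case hopbound or diameter for graphs with $n$ nodes and $m$ edges, as a function of $n$.}
\end{table}

For budgets close to $n^2$, sparse hard instances appear in \cite{Hesse03, VXX24}, and in work on hub labelings and two-hop hopsets \cite{KUZ19, KKR26}.
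Shortcut sets that may also add new nodes are studied in \cite{Reviving25, BFHHS26}; we make no claims about that model.

\subsection{Our Results}

Our first theorem settles the problem for exact hopsets on $O(m)$ edges, up to a logarithmic factor:

\begin{theorem} \label{thm:hoplinear}
For every constant $c \ge 1$ and all large $n$, there is an undirected weighted graph with $n$ nodes and at most $n$ edges in which every exact hopset on at most $cn$ edges has hopbound $\Omega(n^{1/2})$.
\end{theorem}

The hidden constant depends only on $c$.
Our second theorem covers the rest of the tradeoff:

\begin{theorem} \label{thm:hopall}
For all large $n$ and all $n \le s \le n^2$, there is an undirected weighted graph with $n$ nodes and at most $n$ edges in which every exact hopset on at most $s$ edges has hopbound at least
$$\frac{n}{\sqrt{s}} \cdot 2^{-O(\log^{2/3} n)}.$$
\end{theorem}

Both theorems use polynomially bounded integer weights, and both also hold for directed acyclic graphs.
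Parallel algorithms for exact shortest paths achieve almost linear work and depth $n^{1/2+o(1)}$ \cite{RHMGZ23, CF23}.
By Theorem \ref{thm:hopall}, running Bellman--Ford after adding an exact hopset on $m^{1+o(1)}$ edges cannot improve this exponent, however the hopset is chosen.
What remains is the lower order term:

\begin{oq}
Is the factor $2^{-O(\log^{2/3} n)}$ in Theorem \ref{thm:hopall} an artifact of the proof, or can sparse graphs beat folklore sampling by more than a polylogarithmic factor at some budget?
\end{oq}

Our third theorem is for shortcut sets:

\begin{theorem} \label{thm:shortcut}
For every constant $c \ge 1$ and all large $n$, there is a directed acyclic graph with $n$ nodes and at most $n$ edges in which every shortcut set on at most $cn$ edges leaves diameter $\Omega(n^{1/4})$.
For any budget $n \le s \le n^2$ in place of $cn$, the same holds with diameter at least $(n/s^{3/4}) \cdot 2^{-O(\log^{2/3} n)}$.
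\end{theorem}

This brings the lower bound for budget $O(m)$ level with the best known lower bound for budget $O(n)$.
Unlike the first two theorems, it is not known to be tight:

\begin{oq}
Can every directed graph be shortcut to diameter $n^{1/4+o(1)}$ with $O(m)$ edges?
\end{oq}

Our construction resembles the lower bound method for subset distance preservers in \cite{Bodwin21}, which uses the \emph{obstacle product} of Abboud and Bodwin \cite{AB17}.
There, one starts with a layered outer graph whose unique shortest paths are lines of many slopes.
One then inserts copies of an inner graph, and routes each line through its own inner path.
The inner weights are placed on a small enough scale that they do not disturb the outer choice of line.
In \cite{Bodwin21} the inner paths are edge-disjoint, since the aim is to force many edges.
Our product serves the opposite purpose.
Our inner graph has far fewer edges than paths, and neighboring copies of it overlap.
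A line is steered to the correct inner path by its slope alone, and a separation of scales is applied once for each digit of that slope.

Two ingredients come from earlier work.
The existence of small graphs with very many \emph{parametric} shortest paths is due to Carstensen \cite{Carstensen83}; see also \cite{MS01, GR19}.
Our inner graph is a variant of hers, arranged so that its labels are nearly as small as the number of paths allows.
The idea of giving each layer its own offset, and the counting argument that exploits it, are due to Bodwin and Hoppenworth \cite{BH23}.
We use bit-reversal offsets, following \cite{VXX24}.
All proofs below are self-contained.

\section{Small Graphs with Many Parametric Shortest Paths}

In this section we build the inner graph.
We write $[x] := \{0, \dots, x-1\}$, and logarithms have base $2$.
A directed graph is \emph{layered} if its nodes are split into numbered layers and each edge goes from one layer to the next.
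A function on edges is extended to paths by summation.

Fix an integer $k \ge 2$ and an even integer $q \ge 2$, and set
$$B := 2^{k+2} q, \qquad \Delta := (2B)^k, \qquad A := \left\{ \sum_{i \in [k]} a_i B^i \ : \ a_0, \dots, a_{k-1} \in [q] \right\}.$$
Note that $|A| = q^k$.

\begin{theorem} \label{thm:inner}
There is a layered graph $D$ with layers $0, \dots, 2^k$, whose first layer is a single source and whose last layer is a single sink.
It has at most $4^k q^2$ nodes and at most $4^k q^2$ edges.
Each edge $e$ has an integer \emph{shift} $d(e)$ and an integer \emph{cost} $w(e)$, and there are distinct source--sink paths $\{Q_a\}_{a \in A}$, such that:
\begin{enumerate}
\item Every edge and every source--sink path has shift in $[0, \Delta]$ and cost in $[-\Delta^2, \Delta^2]$.
\item If $a \in A$ and $\lambda$ is a real number with $|\lambda - 2a| < 1$, then $Q_a$ is the unique source--sink path $Q$ that minimizes $w(Q) - \lambda\, d(Q)$.
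\end{enumerate}
\end{theorem}

Here is the idea.
Suppose a path must choose a value $x \in [q]$, with shift $B^j x$ and cost $B^{2j}x^2$.
The optimal choice will be the digit $a_j$, provided that the cost also contains the cross term $2B^j x \sum_{i > j} a_i B^i$.
Remembering the higher digits would take about $q^k$ nodes.
Instead, the graph remembers only the sum of all values chosen so far.
The higher digits are chosen \emph{again} later, and the cross term is collected by multiplying them with this sum.

\begin{definition} [Steps and Levels]
Let $T := 2^k - 1$.
The \emph{steps} are the integers $1, \dots, T$.
Step $t$ has \emph{level} $j(t) = i \in [k]$ if $t$ is an odd multiple of $h_i := 2^{k-1-i}$.
\end{definition}

There are $2^i$ steps of level $i$.
For example, when $k=3$ the levels of the steps are $2,1,2,0,2,1,2$.
Let $b(t) := B^{j(t)}$ for each step $t$, and let $b(0) := b(2^k) := 0$.
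For a step $t$ of level $i$, define the coefficient
$$c_t := 2B^i \big( b(t - h_i) - b(t + h_i) \big).$$
For a step $u$ and a level $i$, let $\sigma(u,i)$ be the sum of $c_t$ over all steps $t > u$ of level $i$.

\begin{lemma} \label{lem:coeff}
Let $u$ be any step and let $t$ be a step of level $i$.
\begin{enumerate}
\item If $i > j(u)$, then $\sigma(u,i) = 2B^{i + j(u)}$.
\item If $i \ge 1$, then $|c_t| \le 2B^{2i-1}$ and $|\sigma(u,i)| \le 2B^{2i-1}$.
If $i = 0$, then $c_t = \sigma(u,i) = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $h := h_i$.
The steps of level $i$ are $h, 3h, \dots, 2^k - h$, so the sum defining $\sigma(u,i)$ telescopes.
It is $0$ if no step of level $i$ comes after $u$.
Otherwise it equals $2B^i\, b(t_0 - h)$, where $t_0$ is the first such step.
If $i > j(u)$, then $u$ is a multiple of $2h$ and $t_0 = u + h$, which gives the first claim.

For the second claim, the numbers $t - h$, $t+h$ and $t_0 - h$ are multiples of $2h$.
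Each of them is therefore $0$, or $2^k$, or a step of level less than $i$.
So $b$ takes values in $[0, B^{i-1}]$ on these numbers when $i \ge 1$, and vanishes on them when $i = 0$.
\end{proof}

We can now define $D$.
For $0 \le t \le T$, layer $t$ consists of the nodes $(t, r)$ for integers $0 \le r \le t(q-1)$.
For each step $t$, each node $(t-1, r)$, and each $x \in [q]$, there is an edge $e$ from $(t-1, r)$ to $(t, r + x)$ with
$$d(e) := B^{j(t)} x, \qquad w(e) := B^{2j(t)} x^2 + c_t\, x\, r.$$
Every node in layer $T$ has an edge to the sink, with shift and cost $0$.
Source--sink paths thus correspond bijectively to sequences $x = (x_1, \dots, x_T) \in [q]^T$.
For $a = \sum_i a_i B^i \in A$, let $Q_a$ be the path of the sequence $x^a$ given by $x^a_t := a_{j(t)}$.
These paths are distinct, since every level has a step.

\begin{proof} [Proof of Theorem \ref{thm:inner}]
Each layer has at most $Tq$ nodes.
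So there are at most $(T+1)Tq + 1$ nodes and at most $T^2q^2 + Tq$ edges, and both numbers are at most $4^k q^2$.
An edge of a step of level $j$ has $0 \le d(e) \le qB^j$.
By Lemma \ref{lem:coeff} and $2T \le B$, it also has
$$|w(e)| \le q^2 B^{2j} + 2B^{2j-1} \cdot q \cdot Tq \le 2q^2 B^{2j}.$$
Summing these bounds over all steps gives
$$\sum_{j \in [k]} 2^j q B^j \le 2q(2B)^{k-1} \le \Delta \qquad \text{and} \qquad \sum_{j \in [k]} 2^j \cdot 2q^2 B^{2j} \le 4q^2 (2B^2)^{k-1} \le \Delta^2,$$
which proves the first property.

For the second property, write $\lambda = 2a + \theta$ with $|\theta| < 1$.
For a sequence $x$, let $r_t(x) := x_1 + \dots + x_{t-1}$.
The quantity to be minimized is
$$F(x) := \sum_{t=1}^T \left( B^{2j(t)} x_t^2 + c_t\, x_t\, r_t(x) - \lambda B^{j(t)} x_t \right).$$
Fix $x \in [q]^T$ and let $\delta := x - x^a$.
The middle terms satisfy
\begin{align*}
\sum_t c_t \big( x_t r_t(x) - x^a_t r_t(x^a) \big)
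&= \sum_t c_t\, \delta_t\, r_t(x) + \sum_t c_t\, x^a_t \sum_{u < t} \delta_u \\
&= \sum_u \delta_u \left( c_u r_u(x) + \sum_{i \in [k]} a_i\, \sigma(u,i) \right).
\end{align*}
Therefore
\begin{equation} \label{eq:diff}
F(x) - F(x^a) = \sum_{u=1}^T \left( B^{2j(u)} \delta_u^2 + g_u \delta_u \right),
\end{equation}
where, writing $j = j(u)$,
$$g_u := 2B^{2j} a_j + c_u r_u(x) + \sum_{i \in [k]} a_i\, \sigma(u,i) - (2a + \theta) B^j.$$
By the first part of Lemma \ref{lem:coeff}, the digits $a_i$ with $i > j$ cancel between the last two terms.
The term $2B^{2j}a_j$ cancels as well, leaving
$$g_u = c_u r_u(x) + \sum_{i \le j} a_i\, \sigma(u,i) - 2B^j \sum_{i < j} a_i B^i - \theta B^j.$$
We claim that $|g_u| < B^{2j}$.
There are two cases, both using the second part of Lemma \ref{lem:coeff}:
\begin{itemize}
\item If $j = 0$, then the first three terms vanish and $|g_u| = |\theta| < 1$.

\item If $j \ge 1$, then the four terms have absolute values at most $2Tq B^{2j-1}$, $4qB^{2j-1}$, $4qB^{2j-1}$, and $B^{2j-1}$, respectively.
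Since $k \ge 2$, we have $2Tq + 8q + 1 = 2^{k+1}q + 6q + 1 < B$.
\end{itemize}
Each $\delta_u$ is an integer, so by the claim each summand in (\ref{eq:diff}) is positive unless $\delta_u = 0$.
Hence $F(x) > F(x^a)$ for all $x \ne x^a$.
\end{proof}

\section{Lower Bounds for Hopsets and Shortcut Sets}

This section proves Theorems \ref{thm:hoplinear}, \ref{thm:hopall}, and \ref{thm:shortcut}.
We keep the notation of the previous section, and we let $\ell$ be a power of $2$.

\subsection{The Product}

For $i \in [\ell]$, let $\rho(i) \in [\ell]$ be the number obtained by reversing the $\log \ell$ binary digits of $i$.

\begin{definition} [The Chain]
The \emph{chain} $C$ consists of copies $D_0, \dots, D_{\ell-1}$ of $D$, called \emph{blocks}, with the sink of each block identified with the source of the next.
An edge $e$ of $D_i$ keeps its shift $d(e)$, and is given the new cost
$$\hat{w}(e) := \ell\, w(e) + 2\rho(i)\, d(e).$$
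\end{definition}

By Theorem \ref{thm:inner}, every edge of $C$ has $|\hat{w}(e)| \le 3\ell\Delta^2$, and every source--sink path $R$ of $C$ has
\begin{equation} \label{eq:range}
0 \le d(R) \le \ell \Delta \qquad \text{and} \qquad |\hat{w}(R)| \le 3\ell^2 \Delta^2.
\end{equation}
Let $A_0$ be the set of $a \in A$ whose digit $a_0$ is even.
Since $q$ is even, the pairs $\{a, a+1\}$ for $a \in A_0$ partition $A$.

\begin{definition} [Directions]
A \emph{direction} is a pair $(a,z) \in A_0 \times [\ell]$.
Its path $R_{a,z}$ in $C$ follows $Q_{a+1}$ in the blocks $D_i$ with $\rho(i) < z$, and follows $Q_a$ in all other blocks.
\end{definition}

\begin{lemma} \label{lem:convex}
Let $(a,z)$ be a direction, and let $R \ne R_{a,z}$ be a source--sink path of $C$ with $d(R) = d(R_{a,z})$.
Then $\hat{w}(R) > \hat{w}(R_{a,z})$.
\end{lemma}
\begin{proof}
Let $\Lambda := \ell(2a+1) + 2z - 1$.
On the block $D_i$ we have $\hat{w} - \Lambda d = \ell\,(w - \lambda_i d)$, where
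$$\lambda_i := 2a + 1 + \frac{2(z - \rho(i)) - 1}{\ell}.$$
If $\rho(i) < z$ then $2a+1 < \lambda_i < 2a+3$, and otherwise $2a - 1 < \lambda_i < 2a+1$.
By Theorem \ref{thm:inner}, $R_{a,z}$ follows the unique minimizer of $\hat{w} - \Lambda d$ in each block.
So it is the unique minimizer over all source--sink paths of $C$.
The lemma follows, since the two paths have equal shifts.
\end{proof}

Let $\Gamma$ be a finite abelian group, and let $\chi$ assign an element of $\Gamma$ to each edge of $C$.

\begin{definition} [Product Graph and Critical Paths]
The \emph{product graph} $G$ has node set $V(C) \times \Gamma$.
For each edge $e = (u,v)$ of $C$ and each $y \in \Gamma$, it has an edge from $(u,y)$ to $(v, y + \chi(e))$.
Given a starting node above the source of $C$, each source--sink path of $C$ \emph{lifts} to a unique path in $G$.
The \emph{critical paths} are the lifts of the paths $R_{a,z}$, over all directions and all $|\Gamma|$ starting nodes.
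\end{definition}

When $\chi$ is the shift, the nodes above the sources of the blocks form the outer graph, and the critical paths are rounded lines through it.
The graph $G$ is layered, with layers $0, \dots, 2^k\ell$.
It has at most $M$ nodes, at most $M$ edges, and exactly $p$ critical paths, where
$$M := 4^k q^2 \ell\, |\Gamma| \qquad \text{and} \qquad p := \frac{q^k \ell\, |\Gamma|}{2} = \frac{q^{k-2}}{2 \cdot 4^k} \cdot M.$$
So for $k \ge 3$ and large $q$, the critical paths greatly outnumber the edges.

We say that the critical paths are \emph{consistent} if, whenever two of them share two nodes, they agree between those nodes.
The \emph{span} of a pair of nodes is the difference of their layer numbers divided by $2^k$.
Thus the endpoints of a critical path have span $\ell$.

\begin{lemma} \label{lem:overlap}
If the critical paths are consistent, then a pair of nodes $u,v$ of span $x \ge 2$ is contained in at most $4\ell/x$ critical paths.
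\end{lemma}
\begin{proof}
Let $g$ be the power of $2$ with $x/4 < g \le x/2$.
Since $x \ge 2g$, the layers from $u$ to $v$ contain $g$ whole blocks $D_i$, whose indices form a set $I = \{tg, \dots, tg + g - 1\}$ for some integer $t$.
The indices in $I$ agree in their high bits and take all values in their lowest $\log g$ bits.
So $\rho(I)$ is a full residue class modulo $\ell/g$ within $[\ell]$.

By consistency, all critical paths containing $u$ and $v$ make the same choices in these blocks.
The choice in any one block determines $a$, because the pairs $\{a,a+1\}$ are disjoint.
Suppose two of these paths have directions $(a,z)$ and $(a,z')$ with $z' - z \ge \ell/g$.
Then some $i \in I$ has $z \le \rho(i) < z'$, and the two paths differ in $D_i$, a contradiction.
So at most $\ell/g < 4\ell/x$ directions occur.
Each direction has at most one critical path through $u$.
\end{proof}

\begin{lemma} \label{lem:hops}
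Suppose the critical paths are consistent, and let $H$ be a set of node pairs.
Suppose each critical path can be cut into at most $\ell/4$ subpaths, each of which is a single edge or joins a pair in $H$.
Then $|H| > p/8$.
\end{lemma}
\begin{proof}
Call a subpath \emph{long} if its endpoints have span at least $2$.
A long subpath is not a single edge, so it joins a pair in $H$.
On each critical path, the subpaths that are not long have total span less than $\ell/2$.
Hence the long subpaths of all critical paths have total span more than $p\ell/2$.
By Lemma \ref{lem:overlap}, a pair in $H$ of span $x \ge 2$ contributes at most $x \cdot 4\ell/x = 4\ell$ to this total.
\end{proof}

It remains to choose parameters.
Given $n$ and a budget $s \ge n$, we will take $k \ge 3$ and let $q$ be the least even integer with
$$q^{k-2} \ge 2^{8} \cdot 4^k \cdot \frac{s}{n}.$$
This guarantees that
\begin{equation} \label{eq:enough}
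M \ge n/16 \quad \Longrightarrow \quad p/8 \ge s.
\end{equation}
We use two choices of $k$:
\begin{itemize}
\item \emph{Linear budget.}
When $s = cn$ for a constant $c$, take $k := 3$.
Then $q$ and $\Delta$ are constants.

\item \emph{General budget.}
When $n \le s \le n^2$, take $k := \max\{3, \lceil \log^{1/3} n \rceil\}$.
The number $q_0 := (2^{8+2k} s/n)^{1/(k-2)}$ is at least $4$, so $q \le 2q_0 = 2^{O(\log^{2/3} n)}$.
Also $\Delta = 2^{k(k+3)} q^k \le 2^{k(k+3)} \cdot q^2 \cdot (2q_0)^{k-2}$.
Therefore
\begin{equation} \label{eq:params}
4^k q^2 \le 2^{O(\log^{2/3} n)} \qquad \text{and} \qquad \Delta \le \frac{s}{n} \cdot 2^{O(\log^{2/3} n)}.
\end{equation}
\end{itemize}

\subsection{Exact Hopsets}

Let $G_1$ be the product graph for
$$\Gamma := \zz_{2\ell\Delta}, \qquad \chi(e) := d(e).$$
Let $L := 2^k \ell$ and $W := 3\ell\Delta^2$.
Give each edge above $e$ the positive integer weight $4LW + \hat{w}(e)$.
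We regard $G_1$ as undirected; the argument is unchanged if the orientations are kept.

\begin{lemma} \label{lem:usp}
Each critical path of $G_1$ is the unique shortest path between its endpoints.
\end{lemma}
\begin{proof}
A critical path has $L$ edges, and so has weight at most $L(4L+1)W$.
A path with more than $L$ edges has weight at least $(L+1)(4L-1)W$, which is larger.
So a shortest path between the same endpoints has one node in each layer, and is the lift of a source--sink path $R$ of $C$.

Let $(a,z)$ be the direction of the critical path.
Since the endpoints agree, $d(R) \equiv d(R_{a,z})$ modulo $2\ell\Delta$, and then $d(R) = d(R_{a,z})$ by (\ref{eq:range}).
If $R \ne R_{a,z}$, then Lemma \ref{lem:convex} shows that the lift of $R$ is strictly heavier than the critical path.
\end{proof}

\begin{proof} [Proof of Theorems \ref{thm:hoplinear} and \ref{thm:hopall}]
By Lemma \ref{lem:usp}, the critical paths are consistent: otherwise we could exchange two subpaths and obtain a second shortest path.
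Let $H$ be an exact hopset of $G_1$ with hopbound at most $\ell/4$.
Take a shortest path in $G_1 \cup H$ with at most $\ell/4$ edges between the endpoints of a critical path $\pi$.
Replace each of its edges from $H$ by a shortest path in $G_1$.
The result is a shortest walk in $G_1$, and so it is $\pi$.
Thus Lemma \ref{lem:hops} applies, and $|H| > p/8$.

For this graph we have $M = 2 \cdot 4^k q^2 \Delta\, \ell^2$.
Choose $k$ and $q$ as above, and let $\ell$ be the largest power of $2$ for which $M \le n$.
Then $M > n/4$.
Add isolated nodes so that there are exactly $n$ nodes.
The graph has at most $n$ edges, and its weights are $O(LW) = O(n^2)$.
By (\ref{eq:enough}), every exact hopset on at most $s$ edges has hopbound greater than $\ell/4$, where
$$\ell = \Omega\left( \left( \frac{n}{4^k q^2 \Delta} \right)^{1/2} \right).$$
For a linear budget this is $\Omega(n^{1/2})$, proving Theorem \ref{thm:hoplinear}.
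For a general budget, (\ref{eq:params}) gives $\ell \ge (n/\sqrt{s}) \cdot 2^{-O(\log^{2/3} n)}$, proving Theorem \ref{thm:hopall}.
(If even $\ell = 1$ gives $M > n$, then (\ref{eq:params}) shows that the bound claimed in Theorem \ref{thm:hopall} is below $1$, and there is nothing to prove.)
\end{proof}

\subsection{Shortcut Sets}

For shortcut sets we need unique paths rather than unique shortest paths.
We get these by recording the cost in a second coordinate.
Let $G_2$ be the directed, unweighted product graph for
$$\Gamma := \zz_{2\ell\Delta} \times \zz_{7\ell^2\Delta^2}, \qquad \chi(e) := \big(d(e), \hat{w}(e)\big).$$

\begin{lemma} \label{lem:up}
Each critical path of $G_2$ is the only path between its endpoints.
\end{lemma}
\begin{proof}
Consider a critical path with direction $(a,z)$.
Any path with the same endpoints is the lift of a source--sink path $R$ of $C$ with $\chi(R) = \chi(R_{a,z})$ in $\Gamma$.
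By (\ref{eq:range}), the two shifts differ by at most $\ell\Delta$, and the two costs differ by at most $6\ell^2\Delta^2$.
So $d(R) = d(R_{a,z})$ and $\hat{w}(R) = \hat{w}(R_{a,z})$ as integers.
By Lemma \ref{lem:convex}, $R = R_{a,z}$.
\end{proof}

\begin{proof} [Proof of Theorem \ref{thm:shortcut}]
By Lemma \ref{lem:up}, the critical paths are consistent.
Let $H$ be a shortcut set for which $G_2 \cup H$ has diameter at most $\ell/4$.
Take a path in $G_2 \cup H$ with at most $\ell/4$ edges between the endpoints of a critical path $\pi$, and replace each of its shortcuts by a path in $G_2$.
The result must be $\pi$.
So Lemma \ref{lem:hops} gives $|H| > p/8$.

This time $M = 14 \cdot 4^k q^2 \Delta^3 \ell^4$.
Choose $k$ and $q$ as above, and let $\ell$ be the largest power of $2$ for which $M \le n$.
Then $M > n/16$.
Add isolated nodes so that there are exactly $n$ nodes; there are at most $n$ edges.
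By (\ref{eq:enough}), every shortcut set on at most $s$ edges leaves diameter greater than $\ell/4$, where
$$\ell = \Omega\left( \left( \frac{n}{4^k q^2 \Delta^3} \right)^{1/4} \right).$$
For a linear budget this is $\Omega(n^{1/4})$.
For a general budget, (\ref{eq:params}) gives $\ell \ge (n/s^{3/4}) \cdot 2^{-O(\log^{2/3} n)}$.
As before, if no choice of $\ell$ has $M \le n$, then the claimed bound is below $1$ and holds trivially.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB17}
A.~Abboud and G.~Bodwin.
The 4/3 additive spanner exponent is tight.
\emph{Journal of the ACM}, 64(4), 2017.

\bibitem{BFHHS26}
A.~Bernstein, H.~Fleischmann, B.~Haeupler, G.~Hoppenworth, and T.~Saranurak.
Polynomial lower bounds for Steiner shortcuts via test functions.
arXiv:2611.07043, 2026.

\bibitem{Reviving25}
A.~Bernstein, H.~Fleischmann, M.~Probst Gutenberg, B.~Haeupler, G.~Hoppenworth, Y.~Jiang, G.~Z.~Li, S.~Pettie, T.~Saranurak, and L.~Schiller.
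Reviving Thorup's shortcut conjecture.
arXiv:2510.24954, 2025.

\bibitem{Bodwin21}
G.~Bodwin.
New results on linear size distance preservers.
\emph{SIAM Journal on Computing}, 2021. arXiv:1605.01106.

\bibitem{BH23}
G.~Bodwin and G.~Hoppenworth.
Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt{n}$ barrier.
In \emph{FOCS}, 2023.

\bibitem{CF23}
N.~Cao and J.~T.~Fineman.
Parallel exact shortest paths in almost linear work and square root depth.
In \emph{SODA}, 2023.

\bibitem{Carstensen83}
P.~J.~Carstensen.
\emph{The Complexity of Some Problems in Parametric Linear and Combinatorial Programming}.
PhD thesis, University of Michigan, 1983.

\bibitem{Fineman20}
J.~T.~Fineman.
Nearly work-efficient parallel algorithm for digraph reachability.
\emph{SIAM Journal on Computing}, 2020.

\bibitem{GR19}
K.~Gajjar and J.~Radhakrishnan.
Parametric shortest paths in planar graphs.
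In \emph{FOCS}, 2019.

\bibitem{Hesse03}
W.~Hesse.
Directed graphs requiring large numbers of shortcuts.
In \emph{SODA}, 2003.

\bibitem{HXX25}
G.~Hoppenworth, Y.~Xu, and Z.~Xu.
New separations and reductions for directed preservers and hopsets.
In \emph{SODA}, 2025. arXiv:2411.08151.

\bibitem{HP21}
S.-E.~Huang and S.~Pettie.
Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts.
\emph{SIAM Journal on Discrete Mathematics}, 2021.

\bibitem{JLS19}
A.~Jambulapati, Y.~P.~Liu, and A.~Sidford.
Parallel reachability in almost linear work and square root depth.
In \emph{FOCS}, 2019.

\bibitem{KP22}
S.~Kogan and M.~Parter.
New diameter-reducing shortcuts and directed hopsets: Breaking the $O(\sqrt{n})$ barrier.
In \emph{SODA}, 2022.

\bibitem{KKR26}
T.~Kopelowitz, A.~Korin, and L.~Roditty.
Hardness results for approximate distance labeling in sparse graphs.
arXiv:2611.02821, 2026.

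\bibitem{KUZ19}
A.~Kosowski, P.~Uzna{\'n}ski, and G.~Zuzic.
Hardness of exact distance queries in sparse graphs through hub labeling.
In \emph{PODC}, 2019.

\bibitem{LVWX22}
K.~Lu, V.~Vassilevska Williams, N.~Wein, and Z.~Xu.
Better lower bounds for shortcut sets and additive spanners via an improved alternation product.
In \emph{SODA}, 2022.

\bibitem{MS01}
K.~Mulmuley and P.~Shah.
A lower bound for the shortest path problem.
\emph{Journal of Computer and System Sciences}, 2001.

\bibitem{RHMGZ23}
V.~Rozho{\v n}, B.~Haeupler, A.~Martinsson, C.~Grunau, and G.~Zuzic.
Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances.
In \emph{STOC}, 2023.

\bibitem{Thorup92}
M.~Thorup.
On shortcutting digraphs.
In \emph{WG}, 1992.

\bibitem{UY91}
J.~D.~Ullman and M.~Yannakakis.
High-probability parallel transitive-closure algorithms.
\emph{SIAM Journal on Computing}, 1991.

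\bibitem{VXX24}
V.~Vassilevska Williams, Y.~Xu, and Z.~Xu.
Simpler and higher lower bounds for shortcut sets.
In \emph{SODA}, 2024.

\end{thebibliography}

\end{document}
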